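\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{\bf High-dimensional Inference with Missing Covariates -- A Sharp Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many incomplete records are needed for root-$n$ inference on a regression coefficient when the dimension $p$ is proportional to $n$, the covariance is unknown and nothing is sparse. The data are Gaussian and missing completely at random. The pattern is arbitrary, provided that each pair of variables is observed together in a positive fraction of the records. The answer depends on one number $r_*$, the Perron root of an explicit operator. If $r_*<1$, we find the exact local minimax variance and attain it in polynomial time, with confidence intervals and asymptotic FDR control. If $r_*>1$, every estimator loses a power of $n$, and every valid test is powerless against some signals that are polynomially larger than $n^{-1/2}$. For uncorrelated covariates, $r_*$ is asymptotically the largest eigenvalue of the matrix of reciprocal pairwise sample sizes. If entries are observed independently with probability $\rho$, the transition is at $n=\tr M^{-2}\ge p/\rho^2$, where $M$ is the fraction of observed information. Reaching the exact threshold uses a working covariance close to the true one. Without it, the same method is valid for every well-conditioned covariance above a second explicit threshold.
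\end{abstract}

\noindent{\it Keywords:} incomplete data, FDR control, proportional asymptotics, efficiency bound, higher-order $U$-statistics

\section{Introduction}

Selecting variables with a guarantee on the false discovery rate (FDR) usually starts from a reliable test for each coefficient. With complete Gaussian data it is clear when such tests are available. If $n>p$, least squares is unbiased for every design covariance and its variance is proportional to $1/(n-p)$.

Missing covariates destroy this picture. If ten percent of the entries of a wide table are absent at random, there is typically no complete record. The likelihood is then unbounded, and the covariance cannot be estimated consistently when $p$ is proportional to $n$. Jiang et al.\ \cite{abslope} proposed adaptive Bayesian SLOPE (ABSLOPE) for this situation. Their simulations, with $n=p$ and $10$ to $30\%$ of entries missing, show an FDR near the nominal level that deteriorates with correlation, with the missing rate and with the number of signals. This leaves a basic question open. What replaces the condition $n>p$, and the variance $1/(n-p)$, when covariates are missing?

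\subsection{Our contribution}

We attach a number $r_*$ to the missing pattern and the covariance, and prove that root-$n$ inference has a phase transition at $r_*=1$.

\begin{enumerate}
\item Below the threshold, a polynomial-time estimator is asymptotically normal and can be studentized (Theorem~\ref{th:up}). It yields FDR control (Corollary~\ref{cor:fdr}). It needs no complete records, no sparsity and no knowledge of the missingness probabilities.
\item Its variance is the exact local minimax variance (Theorem~\ref{th:low}(a) and Corollary~\ref{cor:phase}). This variance is in general larger than the Cram\'er--Rao bound, and it diverges as $r_*\uparrow1$.
\item Above the threshold, the minimax squared error is at least $n^{-1+c}$, and signals of size $n^{-1/2+c}$ cannot be reliably detected (Theorem~\ref{th:low}(b,c)). This holds even if the covariance is known up to a factor $1\pm\delta$, for any fixed $\delta>0$.
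\end{enumerate}

The threshold is explicit. Let $n_{jk}$ be the number of records in which variables $j$ and $k$ are both observed. Near uncorrelated designs, the condition $n>p$ becomes
\[
\lambda_{\max}\big((1/n_{jk})_{j,k\le p}\big)<1 .
\]
Suppose that covariates are observed independently with probability $\rho$. Then the condition reads $\rho^2n>p$, and at $\Sigma=I$ the efficient variance is $\rho/(\rho^2n-p)$. Correlation can only raise this threshold.

The estimator takes a working covariance as input. As with locally efficient estimators in the missing data literature \cite{rrz}, a good working covariance gives optimality, while a wrong one costs sample size and efficiency but introduces no first-order bias.

\subsection{Previous work on inference with missing data}

Most high-dimensional theory assumes sparsity. Loh and Wainwright \cite{lw} obtained estimation rates. Wang et al.\ \cite{wwbs} showed that an unknown covariance costs a factor $\rho^{-2}$, and built confidence intervals when both the coefficients and the precision matrix are sparse. Xue, Ma and Li \cite{xml} treated inference under blockwise missingness. Risebrow and Berrett \cite{rb} found minimax $\ell_2$ rates up to constants, with and without sparsity. These results do not locate the boundary of root-$n$ inference when $p/n$ is constant. In that regime, Jurczak and Rohde \cite{jr} studied the spectrum of the sample covariance with missing entries, and Verchand and Montanari \cite{vm} computed the risk of ridge logistic regression after imputation.

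Our estimator is a higher-order $U$-statistic in the tradition of Robins et al.\ \cite{robins}. Unbiased estimation of a polynomial approximation to an inverse covariance is due to Kong and Valiant \cite{kv}, and is discussed under proportional asymptotics by Chen, Liu and Mukherjee \cite{clm}. For complete data under weak moment conditions, Chang and Kuchibhotla \cite{ck} use statistics of logarithmic order to obtain normality when $p\log^2 n=o(n)$. To reach a sharp constant in $p/n$, we need the exact exponential rate of the variance at each order. The principle that crossing terms are negligible comes from random matrix theory \cite{bbvh}; we prove a version for logarithmic orders by a rank argument of the kind used for tensor networks. Our lower bound starts from the inequalities of Bhattacharyya \cite{bhat} and van Trees \cite{gl}, and transports a Gaussian prior along a polynomial vector field to remove the requirement of unbiasedness.

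Section~\ref{sec:model} sets out the model and defines $r_*$. Section~\ref{sec:est} gives the procedure and Section~\ref{sec:opt} its optimality. Section~\ref{sec:app} computes the threshold for common patterns, and Section~\ref{sec:disc} discusses limitations. All proofs are in the Appendix.

\section{Statistical model and assumptions}\label{sec:model}

Put $d=p+1$. The records $\xi_i=(X_i,y_i)\in\mathbb R^d$, $i\le n$, are independent $\mathcal N(0,\Sigma)$ vectors. Write $\Gamma=\mathrm{Cov}(X_i)$ and $\gamma=\mathrm{Cov}(X_i,y_i)$. Then
\[
y_i=X_i^\top\beta+\varepsilon_i,\qquad \beta=\Gamma^{-1}\gamma,\qquad \varepsilon_i\sim\mathcal N(0,\sigma^2).
\]
The target is $u^\top\beta$ for a unit vector $u$, for example a single coefficient. Let $\HH$ be the space of symmetric $d\times d$ matrices with $\ip A{A'}=\tr(A^\top A')$. Unmarked norms are Euclidean, that is, Frobenius or Hilbert--Schmidt.

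\subsection{Assumptions for missing values}

In record $i$ we see the coordinates in a set $O_i$. The pattern $(O_1,\dots,O_n)$ is independent of the data (MCAR), and we condition on it. Let $n_{jk}=\#\{i:j,k\in O_i\}$. The statistician chooses a working covariance $\Sigma_0$, with covariate block $\Gamma_0$. For a fixed $K\ge2$ we assume:
\begin{equation}\tag{A}
p\le Kn,\qquad \min_{j,k\le d}n_{jk}\ge n/K,\qquad K^{-1}I\preceq\Sigma,\Sigma_0\preceq KI .
\end{equation}
Limits are taken as $n\to\infty$, uniformly over (A) and $u$. The constants $c,C>0$ depend only on $K$ unless other dependence is indicated.

\subsection{A linear estimate of the covariance}

Let $P_i$ be the inverse of the $O_i\times O_i$ block of $\Sigma_0$, padded with zeros. The vector $P_i\xi_i$ is observed. Define
\begin{equation}\label{eq:lin}
\cI(A)=\sum_iP_iAP_i,\qquad \widehat\Sigma=\cI^{-1}\Big(\sum_iP_i\xi_i\xi_i^\top P_i\Big).
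\end{equation}
This estimate is unbiased for every $\Sigma$. Its covariance operator on $\HH$ is
\[
2\,\cI^{-1}\cX\cI^{-1},\qquad\text{where}\quad \cX(A)=\sum_i(P_i\Sigma P_i)A(P_i\Sigma P_i).
\]
For $\Sigma_0=I$, $\widehat\Sigma$ is the pairwise-complete covariance. For $\Sigma_0=\Sigma$, its covariance $2\cI^{-1}$ is the inverse Fisher information.

Both $P_i$ and $P_i\Sigma P_i$ are comparable to the coordinate projection on $O_i$. Hence $\ip A{\cI A}$ and $\ip A{\cX A}$ are comparable to $\sum n_{jk}A_{jk}^2$, and the eigenvalues of $\cI$ and $\cX$ lie in $[cn,Cn]$.

\subsection{The critical number}

Let $\Omega$ be the linear map $(X,y)\mapsto(\Gamma^{-1/2}X,(y-X^\top\beta)/\sigma)$, and put $G=\Omega(\widehat\Sigma-\Sigma)\Omega^\top$. The covariance operator $\cC$ of $G$ has eigenvalues in $[c/n,C/n]$. A superscript $\circ$ restricts a vector or a matrix to the first $p$ coordinates. On $p\times p$ matrices define
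\begin{equation}\label{eq:r}
\cT(H)=\E[G^\circ HG^\circ],\qquad r(\Sigma,\Sigma_0)=\|\cT\|_\op,\qquad r_*=r(\Sigma,\Sigma).
\end{equation}
The map $\cT$ is self-adjoint and completely positive. By the Perron--Frobenius theorem for positive maps \cite{ehk}, $r$ is an eigenvalue with a positive semidefinite eigenvector. So $r$ is the maximum of $\E\tr(HG^\circ HG^\circ)$ over $H\succeq0$ with $\|H\|=1$, and it is increasing in $\cC$. The Cram\'er--Rao inequality then gives $r(\Sigma,\Sigma_0)\ge r_*$.

Put $a=(\sigma\Gamma^{-1/2}u,0)$, $b=e_d$ and $A_{xx'}=\E[(Gx)^\circ(Gx')^{\circ\top}]$. When $r<1$, define
\begin{equation}\label{eq:v}
v_u(\Sigma,\Sigma_0)=\E(a^\top Gb)^2+\ip{A_{aa}}{(\mathrm{Id}-\cT)^{-1}A_{bb}}+\ip{A_{ab}}{(\mathrm{Id}-\cT)^{-1}A_{ba}},
\end{equation}
and $v_*=v_u(\Sigma,\Sigma)$. The first term of $v_*$ is the Cram\'er--Rao bound.

\subsection{Motivation}

Let $\Pi$ be the projection on the first $p$ coordinates. If $\Omega\Sigma'\Omega^\top=I+\Delta$, then $u^\top\beta(\Sigma')-u^\top\beta(\Sigma)$ equals
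\begin{equation}\label{eq:psi}
\psi(\Delta)=a^\top(I+\Pi\Delta\Pi)^{-1}\Delta b=a^\top\Delta b-a^\top\Delta\Pi\Delta b+a^\top\Delta\Pi\Delta\Pi\Delta b-\cdots.
\end{equation}
We shall see that estimating the $k$th term without bias costs a variance of order $r^{k-1}/n$. These costs add up to \eqref{eq:v} if $r<1$, and they diverge if $r>1$. The lower bound shows that accepting bias does not help.

\section{Parameter estimation and model selection}\label{sec:est}

\subsection{The estimator}

Fix $\epsilon\in(0,1/2]$. Choose $\eta\in(0,K^{-2})$ so small that
\begin{equation}\label{eq:eta}
\frac{\zeta^2(1-\epsilon)}{1-\eta}<1,\qquad\text{where }\zeta=\frac{1+\eta}{1-\eta K^2}.
\end{equation}
Set $D=\lceil K^2\log n\rceil$ and $B=\lceil D/\eta\rceil$. We write $(B)_k$ for a falling factorial.

\begin{enumerate}
\item Assign the records independently and uniformly to $B$ groups. Let $\cI_g$ be the operator in \eqref{eq:lin} for group $g$. Redraw until $\|B\cI_g-\cI\|_\op\le n^{2/3}$ for all $g$.
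\item Compute \eqref{eq:lin} within each group. This gives independent unbiased estimates $\widehat\Sigma_g$, with blocks $\widehat\Gamma_g$ and $\widehat\gamma_g$.
\item With $R_g=I-\widehat\Gamma_g/K$, return
\begin{equation}\label{eq:est}
\widehat\beta=\frac1K\sum_{m=0}^{D-1}\frac1{(B)_{m+1}}\sum_{g_0,\dots,g_m\ \rm distinct}R_{g_m}\cdots R_{g_1}\widehat\gamma_{g_0}.
\end{equation}
\end{enumerate}
For a set $S$ of groups, let $w_S$ be the sum of these products over all orderings of $S$. Then $w_{\{g\}}=\widehat\gamma_g$, and $w_S=\sum_{g\in S}R_gw_{S\setminus g}$ for larger sets. Since $2^B=n^{O(1)}$, this recursion computes \eqref{eq:est} exactly in polynomial time for fixed $K$ and $\epsilon$.

\subsection{Standard errors}

Let $\widetilde\beta(S)$ be \eqref{eq:est} computed from the groups in $S$, with a smaller degree $D_0$. For $m=2,\dots,D_0+1$, draw $B$ independent uniform pairs $(S,S')$ of disjoint sets of $\lfloor B/m\rfloor$ groups. Let $\widehat s_m$ be the average of $\frac12\{u^\top\widetilde\beta(S)-u^\top\widetilde\beta(S')\}^2$ over these pairs. Interpolate the points $(m,\widehat s_m)$ by a polynomial of degree at most $D_0$ that vanishes at $0$. Let $\widehat v_u$ be the larger of $n^{-2}$ and its value at $1$. We let $D_0\to\infty$ sufficiently slowly.

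\begin{theorem}\label{th:up}
Assume {\rm(A)} and $r(\Sigma,\Sigma_0)\le1-\epsilon$. Then $v_u=v_u(\Sigma,\Sigma_0)$ lies in $[c/n,C/(\epsilon n)]$, and
\[
\frac{\E(u^\top\widehat\beta-u^\top\beta)^2}{v_u}\to1,\qquad
\frac{\widehat v_u}{v_u}\xrightarrow{P}1,\qquad
\frac{u^\top\widehat\beta-u^\top\beta}{\sqrt{\widehat v_u}}\xrightarrow{d}\mathcal N(0,1).
\]
\end{theorem}

\subsection{FDR control}

Fix $q,\kappa\in(0,1)$. Apply the Benjamini--Hochberg procedure \cite{bh} at level $q$ to the two-sided normal $p$-values of $\widehat\beta_j/\sqrt{\widehat v_{e_j}}$. Report its selection if it contains at least $\kappa p$ variables, and the empty set otherwise.

\begin{cor}\label{cor:fdr}
Under the conditions of Theorem~\ref{th:up}, with $p\to\infty$, we have $\limsup\mathrm{FDR}\le q$. If at least $2\kappa p$ coefficients exceed $t_nn^{-1/2}$ in absolute value, where $t_n\to\infty$, the expected fraction of them that is selected tends to one.
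\end{cor}

\section{Optimality and the phase transition}\label{sec:opt}

Let $\Theta_\delta=\{\Sigma':(1-\delta)\Sigma\preceq\Sigma'\preceq(1+\delta)\Sigma\}$, and define the local minimax risk
\[
\mathcal R_n(\delta)=\inf_T\sup_{\Sigma'\in\Theta_\delta}\E_{\Sigma'}\{T-u^\top\beta(\Sigma')\}^2 .
\]
The estimator $T$ may depend on $\Sigma$, on $\delta$ and on the pattern. No computational restriction is imposed.

\begin{theorem}\label{th:low}
Assume {\rm(A)} and fix $\delta,\epsilon\in(0,1/2]$.
\begin{enumerate}
\item[(a)] If $r_*\le1-\epsilon$, then $\mathcal R_n(\delta)\ge(1-o(1))v_*$.
\item[(b)] If $r_*\ge1+\epsilon$, then $\mathcal R_n(\delta)\ge n^{-1+c}$ for large $n$, with $c=c(K,\epsilon,\delta)>0$.
\item[(c)] Let $r_*\ge1+\epsilon$, $\beta_j(\Sigma)=0$ and $\alpha'>\alpha$. There is $c=c(K,\epsilon,\delta,\alpha'-\alpha)>0$ such that, for large $n$, every test of $\beta_j=0$ with level $\alpha$ on $\Theta_\delta$ has power at most $\alpha'$ at some $\Sigma'\in\Theta_\delta$ with $|\beta_j(\Sigma')|\ge n^{-1/2+c}$.
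\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:phase}
If $r_*\le1-\epsilon$, then $\lim_{\delta\to0}\limsup_n|\mathcal R_n(\delta)/v_*-1|=0$. The limit is attained by \eqref{eq:est} with $\Sigma_0$ equal to the center of $\Theta_\delta$.
\end{cor}

\begin{remark}
For the root-$n$ rate, as opposed to the exact constant, it suffices that $\|\Gamma_0-\Gamma\|_\op\le c\epsilon$. This follows from Proposition~\ref{pr:pat}(a) below and the continuity argument of Appendix~\ref{app:cor}. No preliminary knowledge of $\beta$ is needed.
\end{remark}

\section{Application to common missing patterns}\label{sec:app}

Let $\Phi=(1/n_{jk})_{j,k\le p}$ and $\phi=(1/n_{jd})_{j\le p}$.

\begin{prop}\label{pr:pat}
Assume {\rm(A)}.
\begin{enumerate}
\item[(a)] Up to $O(n^{-1/2})$, $r(\Sigma,\Sigma_0)$ depends only on $\Gamma$, $\Gamma_0$ and the pattern of the covariates.
\item[(b)] If $\Gamma$ has condition number $\kappa_\Gamma$, then
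\[
\kappa_\Gamma^{-2}\lambda_{\max}(\Phi)-o(1)\le r_*\le r(\Sigma,I)\le\kappa_\Gamma^{2}\lambda_{\max}(\Phi)+o(1).
\]
\item[(c)] If $\Sigma=I$, $u=e_j$ and $\lambda_{\max}(\Phi)\le1-\epsilon$, then $v_*=(1+o(1))\{(I-\Phi)^{-1}\phi\}_j$.
\item[(d)] Suppose that the entries are observed independently, covariate $j$ with probability $\rho_j$ bounded away from zero. Let $O$ be a random set of observed covariates and $M=\Gamma^{1/2}\,\E[(\Gamma_{OO})^{-1}]\,\Gamma^{1/2}$, with the inverse padded by zeros. Then, up to $o_P(1)$,
\[
r_*=\frac{\tr M^{-2}}n,\qquad r(\Sigma,I)=\frac1n\tr\Big[\big\{I+\Gamma^{-1}\diag\big((\rho_j^{-1}-1)\Gamma_{jj}\big)\big\}^2\Big].
\]
\end{enumerate}
\end{prop}

\paragraph{Independent missing entries.}
The matrix $M$ is the information about the mean in an incomplete record, relative to a complete one. Since $\tr M=\sum_j\rho_j$, Jensen's inequality gives $\tr M^{-2}\ge p/\bar\rho^{\,2}$, where $\bar\rho$ is the average of the $\rho_j$. For diagonal $\Gamma$ the threshold is $n=\sum_j\rho_j^{-2}$. With $30\%$ of entries missing, every covariance requires $n>2.04\,p$. The simulations of \cite{abslope} lie above the threshold, so any validity observed there relies on the sparsity or other structure of the simulated models.

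\paragraph{Blockwise patterns.}
Take $\Gamma=I$ and three equal blocks of covariates, each absent from its own third of the records. No record is complete. The rows of $\Phi$ sum to $5p/(2n)$, so the threshold is $n=2.5\,p$. The same fraction of entries missing independently gives $n=2.25\,p$.

\paragraph{Two-phase sampling.}
Take $\Gamma=I$, with $p_1<n$ covariates always observed and $p_2<n_2$ further ones observed in $n_2$ records only. The condition $\lambda_{\max}(\Phi)<1$ becomes
\[
(1-p_1/n)(1-p_2/n_2)>p_1p_2/n_2^2 .
\]
It holds for $n=4n_2$, $p_1=2n_2$ and $p_2=n_2/10$, where there are more than twice as many covariates as complete records.

\section{Discussion}\label{sec:disc}

The condition $r_*<1$ and the variance \eqref{eq:v} are the incomplete-data counterparts of $n>p$ and of the least squares variance. Several questions remain.

For strongly correlated covariates about which nothing is known, we prove achievability when $r(\Sigma,I)<1$ and impossibility when $r_*>1$. We do not determine the cost of adaptation between these two bounds. The lower bounds carry over to any class of missing at random mechanisms that contains the given MCAR mechanism, but the estimator requires MCAR. Corollary~\ref{cor:fdr} concerns a number of discoveries proportional to $p$, and does not analyze ABSLOPE itself. Finally, the degree of the polynomial running time grows with $K$ and $1/\epsilon$, so a faster equivalent of \eqref{eq:est} would be valuable in practice.

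\appendix
\section{Appendix}

\subsection{Variance of matrix chains}\label{app:chain}

Let $G_1,G_2,\dots$ be independent centered elements of $\HH$ with covariance $\cC$, and put $\varrho=\max(r,1/2)\le C$. A \emph{chain} of length $k$ is a form
\[
Y=x^\top G_1Q_1G_2\cdots Q_{k-1}G_kx',
\]
where $x,x'$ are complex vectors of norm at most one and $Q_l=\Pi Q_l\Pi$ are complex matrices with $\|Q_l\|_\op\le1$. For a permutation $\pi$, let $Y_\pi$ be the same form evaluated at $G_{\pi(1)},\dots,G_{\pi(k)}$. For a $k$-linear form $t$, put $\|t\|_\cC^2=\E|t[G_1,\dots,G_k]|^2$. Then
\[
\Big\|\sum_\pi Y_\pi\Big\|_\cC^2=k!\sum_\pi\E Y\overline{Y_\pi}.
\]

\begin{lemma}\label{le:chain}
For $1\le k\le n^{1/20}$ we have $\sum_\pi|\E Y\overline{Y_\pi}|\le C\varrho^k/n$. The permutations other than the identity and the reversal contribute at most $Ck\varrho^kn^{-17/16}$.
\end{lemma}

\begin{proof}
\emph{Products.} We first show that, for every matrix $A$,
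\begin{equation}\label{eq:run}
\E|\tr(G_1Q_1\cdots Q_{\ell-1}G_\ell A)|^2\le C\varrho^\ell\|A\|^2/n .
\end{equation}
This is clear for $\ell=1$. For $\ell\ge2$, integrating $G_1$ bounds the left side by $(C/n)\E\|Q_1G_2\cdots G_\ell A\|^2$. Since $\cC\preceq C/n$,
\begin{equation}\label{eq:dom}
\E[G_\ell AA^*G_\ell]\preceq(C/n)\|A\|^2I .
\end{equation}
This matrix has Frobenius norm at most $C\sqrt d\|A\|^2/n$. Integrating each of $G_{\ell-1},\dots,G_2$ multiplies that norm by at most $r$, and the final trace costs $\sqrt d$. As $d\le Cn$, \eqref{eq:run} follows.

\emph{Blocks.} Call the pair $\{l,l+1\}$ broken if its elements are not neighbors in the list $\pi(1),\dots,\pi(k)$. Suppose that there are $\nu$ broken pairs. They cut $1,\dots,k$ into $\nu+1$ runs, each of which appears in $\pi$ forwards or backwards. So there are at most $\binom{k-1}\nu(\nu+1)!\,2^{\nu+1}\le2(4k)^\nu$ such permutations. Only the identity and the reversal have $\nu=0$.

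Split each run into its first element, its interior and its last element. This gives $m\le3(\nu+1)$ nonempty blocks, each consecutive in both orders. The two orders define paths $\mathcal P$ and $\mathcal P'$ on the blocks. Each path has exactly $\nu$ edges that the other lacks.

In each of $Y$ and $Y_\pi$, multiply the factors of block $s$ together, including the $Q$ that follows it. The resulting pairs of matrices are independent across $s$. By \eqref{eq:run} and Cauchy--Schwarz, the cross-covariance operator $\cC_s$ of pair $s$ has norm at most $C\varrho^{\ell_s}/n$, where $\ell_s$ is the size of the block. Moreover,
\[
\E Y\overline{Y_\pi}=\ip{T}{(\textstyle\bigotimes_s\cC_s)T'},
\]
where $T$ and $T'$ consist of the end vectors and one $d\times d$ identity matrix for each edge of $\mathcal P$ and $\mathcal P'$, respectively.

\emph{A cut.} Let a set $S$ of blocks cut $e$ edges of $\mathcal P$ and $e'$ edges of $\mathcal P'$. Read tensors as matrices, with rows indexed by the blocks in $S$. A cut edge gives an identity matrix, and an uncut edge gives a vector of norm $\sqrt d$. Thus $T$ has operator norm at most $d^{(m-1-e)/2}$, and $T'$ has nuclear norm at most $d^{(m-1+e')/2}$. The operators $\cC_s$ act by left and right multiplication. Hence
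\[
|\E Y\overline{Y_\pi}|\le C^m\varrho^kn^{-m}d^{\,m-1-(e-e')/2}\le C^m\varrho^kn^{-1-(e-e')/2}.
\]
Choose $S$ by walking along $\mathcal P'$ and switching membership independently with probability $1/4$ at each edge. An edge of $\mathcal P'$ is cut with probability $1/4$. Two blocks that are not adjacent in $\mathcal P'$ are separated with probability at least $3/8$. So some $S$ has $e-e'\ge\nu/8$, which gives
\[
|\E Y\overline{Y_\pi}|\le C^{\nu+1}\varrho^kn^{-1-\nu/16}.
\]
Multiplying by $2(4k)^\nu$ and summing over $\nu$ proves both claims.
\end{proof}

Put $V_k=\|\nabla^k\psi(0)\|_\cC^2/k!$. Also put $v_1=\E(a^\top Gb)^2$ and, for $k\ge2$,
\[
v_k=\ip{A_{aa}}{\cT^{k-2}A_{bb}}+\ip{A_{ab}}{\cT^{k-2}A_{ba}}.
\]
When $r<1$, we have $v_u=\sum_kv_k$.

\begin{lemma}\label{le:V}
Let $1\le k\le n^{1/20}$.
\begin{enumerate}
\item[(a)] For complex symmetric $\Delta$ with $\|\Delta\|_\op\le\delta\le1/2$, $\ \|\nabla^k\psi(\Delta)\|_\cC^2\le Ck!(1-\delta)^{-2k}\varrho^k/n$.
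\item[(b)] $V_k=v_k+O(k\varrho^kn^{-17/16})$.
\item[(c)] $cr^{k-1}/n\le v_k\le C\varrho^k/n$. This part holds for every $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=\Pi(I+\Pi\Delta\Pi)^{-1}\Pi$. Up to sign, $\nabla^k\psi(\Delta)=\sum_\pi Y_\pi$, where $Y$ has ends $Qa$ and $b-Q\Delta b$ and all its links equal $Q$. So (a) follows from Lemma~\ref{le:chain} after rescaling.

Take $\Delta=0$ and $k\ge2$, and let $Z=G_2^\circ\cdots G_{k-1}^\circ$. The chain and its reversal are
\[
Y=(G_1a)^{\circ\top}Z(G_kb)^\circ,\qquad Y'=(G_1b)^{\circ\top}Z(G_ka)^\circ .
\]
We have $\E Y^2+\E YY'=v_k=\frac12\E(Y+Y')^2$. This proves (b). The upper bound in (c) follows from \eqref{eq:run}.

For the lower bound, condition on $Z$. Since $\cC\succeq c/n$, we may replace $G_1$ and $G_k$ by standard Gaussian elements of $\HH$, at the price of a factor $c/n^2$. Then $(G_1a)^\circ$ and $(G_1b)^\circ$ involve disjoint entries, so $Y$ and $Y'$ are uncorrelated. Therefore
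\[
v_k\ge cn^{-2}\E\|Z\|^2=cn^{-2}\tr\cT^{k-2}(I).
\]
Let $H\succeq0$ be a Perron eigenvector with $\tr H=1$. By \eqref{eq:dom}, $rH=\cT H\preceq(C/n)I$. Hence $\tr\cT^{k-2}(I)\ge cnr\tr\cT^{k-2}(H)=cnr^{k-1}$. Finally, $v_1\ge c/n$ because $\cC\succeq c/n$.
\end{proof}

\subsection{Proof of Theorem \ref{th:up}}

In this subsection constants may also depend on $\epsilon$. The bounds on $v_u$ follow from Lemma~\ref{le:V}(c).

\emph{Groups.} Apply the matrix Bernstein inequality \cite{tropp} to operators on $\HH$. With probability at least $1-\exp(-n^{1/4})$, both $\|B\cI_g-\cI\|_\op$ and $\|B\cX_g-\cX\|_\op$ are at most $n^{2/3}$ for every $g$. On this event, $G_g=\Omega(\widehat\Sigma_g-\Sigma)\Omega^\top$ has covariance $(1+O(n^{-1/3}))B\cC$ in the semidefinite order. For any accepted partition this covariance is at most $CB/n$, because $\cX_g\preceq C\cI_g$. The calculation below then bounds the risk by $C^D=n^{O(1)}$, so the exceptional event is negligible. We condition on a good partition.

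\emph{Bias.} The mean of $\widehat\beta$ is
\[
\beta_D=K^{-1}\sum_{m<D}(I-\Gamma/K)^m\gamma .
\]
It satisfies $\|\beta_D-\beta\|\le C(1-K^{-2})^D\le C/n$.

\emph{Variance.} Regard $\psi_D=u^\top\beta_D$ as a polynomial in $\Delta$. Substituting $\widehat\Sigma_g=\Sigma+(\widehat\Sigma_g-\Sigma)$ in \eqref{eq:est} gives the orthogonal decomposition
\begin{equation}\label{eq:hoef}
u^\top(\widehat\beta-\beta_D)=\sum_{k=1}^D\frac1{k!(B)_k}\sum_{g_1,\dots,g_k\ \rm distinct}\nabla^k\psi_D(0)[G_{g_1},\dots,G_{g_k}].
\end{equation}
The $k$th term has variance $(1+o(1))B^kV_{k,D}/(B)_k$, where $V_{k,D}=\|\nabla^k\psi_D(0)\|_\cC^2/k!$.

To compare $V_{k,D}$ with $V_k$, put $\Gamma_z=K(1-z)I+z\Gamma$. Then
\[
\beta^z:=\Gamma_z^{-1}\gamma=K^{-1}\sum_{m\ge0}z^m(I-\Gamma/K)^m\gamma
\]
is holomorphic for $|z|\le1+\eta$. The $k$th derivative of $u^\top\beta^z$ in $\Delta$ is a symmetrized chain with bounded ends and links $z\Gamma^{1/2}\Gamma_z^{-1}\Gamma^{1/2}$. For $|z|=1+\eta$ and an eigenvalue $\lambda$ of $\Gamma$,
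\[
|K-z(K-\lambda)|\ge\lambda(1-\eta K^2).
\]
So the links have norm at most $\zeta$. Cauchy's formula for the coefficients of $z^m$, $m\ge D$, and Lemma~\ref{le:chain} give
\begin{equation}\label{eq:trunc}
\|\nabla^k(\psi_D-\psi)(0)\|_\cC^2/k!\le C(1+\eta)^{-2D}(\zeta^2\varrho)^k/n .
\end{equation}
Now $\varrho\le1-\epsilon$ and $B^k/(B)_k\le(1-\eta)^{-k}$. By \eqref{eq:eta}, $n$ times the variances in \eqref{eq:hoef} are dominated by a convergent geometric series. For fixed $k$, the variance is $v_k+o(1/n)$, by \eqref{eq:trunc} and Lemma~\ref{le:V}(b). Thus the risk is $v_u+o(1/n)$.

\emph{Normality.} Fix $L$ and consider any sum
\[
F=\sum_{k\le L}\ \sum_{g_1,\dots,g_k\ \rm distinct}w_k(g_1,\dots,g_k)\,f_k[G_{g_1},\dots,G_{g_k}],
\]
where $|w_k|\le CB^{-k}$ and each real form $f_k$ is a bounded combination of permuted chains. We claim that $\sqrt nF$ is asymptotically normal.

The $G_g$ are quadratic in Gaussian variables. By Gaussian hypercontractivity, all moments of $\sqrt nF$ are bounded. The part involving a given $G_g$ has variance $O(1/B)$, and hence third absolute moment $O(B^{-3/2})$. Since $F$ is affine in each $G_g$, Lindeberg's method replaces the $G_g$ by Gaussian matrices with the same covariances. The total cost on smooth test functions is $O(B^{-1/2})$.

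After this replacement, the $k$th term lies in the $k$th Wiener chaos. Any split of its arguments into two nonempty sets cuts a link of each chain. As in Appendix~\ref{app:chain}, the kernel for $\sqrt nF$, read as a matrix, has operator norm $O(\sqrt n\,n^{-k/2}d^{(k-2)/2})=O(n^{-1/2})$. Its Euclidean norm is bounded, so all its nontrivial contractions tend to zero. Multiple Wiener integrals of fixed orders with bounded variances and vanishing contractions are jointly asymptotically normal \cite{np,pt}. This proves the claim.

Apply the claim to the first $L$ terms of \eqref{eq:hoef}, and let $L\to\infty$ using the geometric bound on the rest. This gives the normal limit with $v_u$ in place of $\widehat v_u$.

\emph{Standard errors.} Fix $D_0$ and $m$. By \eqref{eq:hoef}, for sets $S,J$ of size $\lfloor B/m\rfloor$,
\[
\mathrm{Cov}\big(u^\top\widetilde\beta(S),u^\top\widetilde\beta(J)\big)=\sum_{k\le D_0}\frac{B^k(|S\cap J|)_k}{(|S|)_k^2}V_{k,D_0}+o(1/n).
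\]
Hence $\E\widehat s_m=\sum_km^kV_{k,D_0}+o(1/n)$. For two independent pairs $(S,S')$ and $(J,J')$, all four cross-intersections have size $(1+o_P(1))B/m^2$. The two differences, multiplied by $\sqrt n$, are therefore asymptotically uncorrelated. By the claim they are jointly asymptotically normal, with bounded moments. So their squares are asymptotically uncorrelated, and $n(\widehat s_m-\E\widehat s_m)\to0$ in probability.

Interpolation gives $\widehat v_u=\sum_kV_{k,D_0}+o_P(1/n)$ once $D_0$ is large. By \eqref{eq:trunc}, this sum is within $C(1+\eta)^{-D_0}/n+o(1/n)$ of $v_u$. All bounds are uniform, so a diagonal argument provides a deterministic sequence $D_0\to\infty$ for which $\widehat v_u/v_u\to1$. \qed

\subsection{An information inequality of all orders}

In this subsection and the next, $\Sigma_0=\Sigma$ and $r=r_*$. Parametrize $\Theta_\delta$ by $h\in\HH$ through $\Delta=\cC^{1/2}h$, with $\|\Delta\|_\op\le\delta$. The Fisher information for $h$ at $0$ is the identity. Derivatives are now taken in $h$, so $\|\cdot\|_\cC$ becomes the Euclidean norm.

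\begin{lemma}\label{le:info}
Let $T$ be a bounded statistic, $f(h)=\E_hT$ and $L\le\log n$. For $h\in\Theta_\delta$ and symmetric tensors $t_k\in\HH^{\otimes k}$,
\[
\Big|\sum_{k=1}^L\ip{\nabla^kf(h)}{t_k}\Big|\le(1+o(1))(1-\delta)^{-L}\,\mathrm{sd}_h(T)\Big(\sum_{k=1}^Lk!\|t_k\|^2\Big)^{1/2}.
\]
In particular, $\|\nabla^kf(h)\|\le C^k\sqrt{k!}\,\mathrm{sd}_h(T)$ for $1\le k\le\log n$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the covariance at $h$, with padded inverse blocks $P_i'\preceq(1-\delta)^{-1}P_i$. For small $A,A'\in\HH$, a Gaussian integral shows that the likelihood ratios of $\Sigma'+A$ and $\Sigma'+A'$ against $\Sigma'$ have inner product
\[
\prod_i\det(I-P_i'AP_i'A')^{-1/2}=\exp\Big(\sum_{\ell\ge1}\frac{x_\ell}\ell\Big),\qquad x_\ell=\frac12\sum_i\tr\{(P_i'AP_i'A')^\ell\}.
\]
Let $S_k$ be the $k$th derivative of the likelihood divided by the likelihood. Only terms of equal degree in $A$ and $A'$ occur above, so the $S_k$ are centered and mutually orthogonal.

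The part of degree $k$ in each variable is $k!^{-1}\sum_\pi\prod x_\ell$, with one factor for each cycle of the permutation $\pi$, $\ell$ being its length. Polarization gives
\[
\E\ip{S_k}t^2=k!\sum_\pi\ip t{\mathcal O_\pi t},
\]
where $\mathcal O_\pi$ is the tensor product over the cycles of the bilinear forms on $\HH^{\otimes\ell}$ defined by $x_\ell$.

In the coordinates $h$, the form for $\ell=1$ is the Fisher information, of norm at most $(1-\delta)^{-2}$. The form $\tr(A_1A_1'\cdots A_\ell A_\ell')$ is an inner product after a permutation of indices, so it has norm at most one. Hence the form for $\ell\ge2$ has norm at most $n(C/n)^\ell\le(C'/n)^{\ell-1}$. Summing over $\pi$ yields
\[
\E\ip{S_k}t^2\le k!(1-\delta)^{-2k}\prod_{j<k}(1+C'j/n)\,\|t\|^2 .
\]
Since $\ip{\nabla^kf}t=\mathrm{Cov}(T,\ip{S_k}t)$, Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:low}}

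We may decrease $\delta$ freely. Put $t_k=\nabla^k\psi(0)/k!$, so that $k!\|t_k\|^2=V_k$. Write $V=\sum_{k\le L}V_k\ge c/n$, where $L$ will be chosen below.

\emph{The priors.} Let $W,W'$ be independent standard Gaussian elements of $\HH$. Since $\cC\preceq C/n$, a net argument gives a constant $K_0$ such that
\[
\mathbb P(\|\cC^{1/2}W\|_\op>K_0)\le e^{-n},\qquad \E\|\cC^{1/2}W\|_\op^k\le C^k\quad(k\le n).
\]
Mollifying an indicator gives a cutoff $\chi(W)\in[0,1]$ that equals $1$ when $\|\cC^{1/2}W\|_\op\le K_0$ and $0$ when $\|\cC^{1/2}W\|_\op\ge2K_0$. It can be chosen with derivatives of order up to $\log n$ bounded by $\exp(C\log^2n)$.

Let $\tau_0=\delta/(16K_0)$ and $\tau\in[\tau_0/2,\tau_0]$. We require
\begin{equation}\label{eq:L}
(C_1/\tau_0)^L\le n^{1/100}
\end{equation}
for a large constant $C_1=C_1(K)$. For $0\le s\le n^{3/5}$, define
\[
U_k(W)=\E_{W'}\,t_k[(W+iW')^{\otimes(k-1)},\,\cdot\,],\qquad U=\sum_{k\le L}\tau^{1-k}U_k,\qquad h_s=\tau W+sU(W).
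\]
The priors are the laws of $h_s$ under the weight $\chi$. The tensor $\E_{W'}(W+iW')^{\otimes m}$ is the Hermite tensor of order $m$. So Gaussian integration by parts gives, for smooth compactly supported $\HH$-valued $J$,
\begin{equation}\label{eq:ibp}
\E\ip{J(W)}{U_k(W)}=\E\ip{\nabla^{k-1}J(W)}{t_k}.
\end{equation}

\emph{Size of the vector field.} On the support of $\chi$,
\begin{equation}\label{eq:U}
\|U\|\le(C/\tau)^Ln^{-1/2},\qquad \|\nabla^\ell U\|_{\HH^{\otimes\ell}\to\HH}\le(C/\tau)^L\sqrt{\ell!}\,/n\quad(\ell\ge1).
\end{equation}
To see this, pair $\nabla^\ell U_k$ with a unit $A\in\HH$. The result is $1/k$ times the $W'$-average of a derivative of order $\ell+1$ of the $k$th term of \eqref{eq:psi}, taken at $W+iW'$, with one argument equal to $A$.

There are at most $k2^k$ ways to place $A$ and the $\ell$ free arguments. Each placement gives a symmetrized chain of length $\ell$. Its links and ends contain $\cC^{1/2}A$ once, and $\|\cC^{1/2}A\|_\op\le Cn^{-1/2}$. The other factors are $\Pi$ and $\cC^{1/2}(W+iW')$, which contribute at most $C^k$ on average. Lemma~\ref{le:chain} supplies the remaining factor $C^\ell\sqrt{\ell!/n}$. For $\ell=0$ only the factor $C^kn^{-1/2}$ appears. This proves \eqref{eq:U}.

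In particular $\|s\cC^{1/2}U\|_\op\le n^{-0.39}$, so $h_s\in\Theta_{\delta/2}$ whenever $\chi\ne0$.

\emph{Differentiating along the priors.} Suppose that $\|\nabla^kf\|\le\varsigma C^k\sqrt{k!}$ on $\Theta_\delta$ for $1\le k\le L$. We claim that
\begin{equation}\label{eq:flow}
\frac d{ds}\E[\chi f(h_s)]=\E\Big[\chi\sum_{k\le L}\ip{\nabla^kf(h_s)}{t_k}\Big]+O(\varsigma n^{-5/6}).
\end{equation}
The left side equals $\sum_k\tau^{1-k}\E\ip{\chi\nabla f(h_s)}{U_k}$. Apply \eqref{eq:ibp} and the chain rule. Terms in which $\chi$ is differentiated total at most $\varsigma e^{-n/2}$. The terms in which every derivative acts on the part $\tau W$ of $h_s$ give the main term of \eqref{eq:flow}.

In any other term, $m$ derivatives act on $\tau W$, and $j\ge1$ blocks of sizes $\ell_1,\dots,\ell_j$ act on $sU$, with $m+\sum\ell_i=k-1$. For a given $j$ there are at most $(j+1)^k\le2^{jk}$ such terms. Each is bounded by
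\[
\tau^{1-k}\,\|\nabla^{m+j+1}f\|\,\|t_k\|\prod_{i\le j}s\|\nabla^{\ell_i}U\|_{\HH^{\otimes\ell_i}\to\HH}.
\]
We have $\|t_k\|\le C^k/\sqrt{k!\,n}$ and $(m+j+1)!\prod\ell_i!\le k^jk!$. By \eqref{eq:U}, the sum of all these terms is at most
\[
\varsigma n^{-1/2}(C/\tau)^L\sum_{j\ge1}\big\{(C/\tau)^Ls/n\big\}^j.
\]
By \eqref{eq:L} this is $O(\varsigma n^{-5/6})$, which proves \eqref{eq:flow}.

By Lemma~\ref{le:V}(a), \eqref{eq:flow} applies to $\psi$ with $\varsigma=n^{-1/2}$. Define
\[
F(\tau)=\E\Big[\chi\sum_{k\le L}\ip{\nabla^k\psi(\tau W)}{t_k}\Big],\qquad\text{so that}\quad F(0)=V\,\E\chi .
\]
Lemma~\ref{le:V}(a) and Cauchy's estimate show that replacing $h_s$ by $\tau W$ changes the main term by at most $C^Ln^{-1.39}$. Hence
\begin{equation}\label{eq:speed}
\frac d{ds}\E[\chi\psi(h_s)]=F(\tau)+O(n^{-4/3}).
\end{equation}

\emph{The risk inequality.} Let $T$ estimate $\psi$ with maximal risk $\varsigma^2$ on $\Theta_\delta$. After clipping, we may assume that $T$ is bounded. Its mean $f$ satisfies $|f-\psi|\le\varsigma$, and $\mathrm{sd}_h(T)\le\varsigma$. By Lemma~\ref{le:info} and \eqref{eq:flow},
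\[
\Big|\frac d{ds}\E[\chi f(h_s)]\Big|\le(1+o(1))(1-\delta)^{-L}\varsigma\sqrt V .
\]
Integrate this and \eqref{eq:speed} over $0\le s\le n^{3/5}$. The two integrals differ by at most $2\varsigma$, and $2\varsigma n^{-3/5}=o(\varsigma\sqrt V)$. Therefore
\begin{equation}\label{eq:risk}
\sqrt{\mathcal R_n(\delta)}\ge(1-o(1))(1-\delta)^L\,\frac{|F(\tau)|-O(n^{-4/3})}{\sqrt V}.
\end{equation}

\emph{Part (a).} Fix $L$. The function $F$ is holomorphic and bounded by $C^L/n$ on the disc $|\tau|\le1/(4K_0)$. So $F(\tau)=F(0)+O(C^L\delta/n)$. Since $\mathcal R_n(\delta)$ is increasing in $\delta$, we may let $\delta\to0$ in \eqref{eq:risk}. This gives $\mathcal R_n\ge\sum_{k\le L}v_k-o(1/n)$ at the original radius. Now let $L\to\infty$ and use Lemma~\ref{le:V}(c).

\emph{Part (b).} Let $L$ be the largest integer allowed by \eqref{eq:L}. It is at least a positive multiple of $\log n$. By Lemma~\ref{le:V}, $V_k\ge cr^k/n$ for $k\le L$, and consequently
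\[
|F(\tau)|\le C(1-\delta)^{-L}V\qquad\text{for complex }|\tau|\le2\tau_0 .
\]
We use the two-constants theorem \cite{rans} in this disc, slit along $[\tau_0/2,\tau_0]$. It states that
\[
|F(0)|\le\Big(\max_{\rm slit}|F|\Big)^\omega\Big(\max_{\rm disc}|F|\Big)^{1-\omega},
\]
where $\omega>0$ is the harmonic measure of the slit seen from $0$. By scaling, $\omega$ is an absolute constant. So some $\tau\in[\tau_0/2,\tau_0]$ satisfies
\begin{equation}\label{eq:F}
|F(\tau)|\ge c(1-\delta)^{L/\omega}V .
\end{equation}
Take $\delta$ so small that $(1-\delta)^{2+2/\omega}(1+\epsilon)\ge1+\epsilon/2$. Then \eqref{eq:risk} gives $\mathcal R_n(\delta)\ge c(1+\epsilon/2)^L/n$, which proves (b).

\emph{Part (c).} Take $u=e_j$, so that $\psi=\beta_j$. Build the priors of part (b) with a much smaller radius $\delta'$. Let $m_s$ be the prior mean of $\psi(h_s)$; then $|m_0|\le C\delta'$. By \eqref{eq:U}, the map $W\mapsto\psi(h_s)$ is $C\delta'n^{-1/2}$-Lipschitz on the convex set $\{\|\cC^{1/2}W\|_\op\le2K_0\}$. Extend it to $\HH$ with the same Lipschitz constant. The Gaussian Poincar\'e inequality then bounds the prior standard deviation of $\psi(h_s)$ by $C\delta'n^{-1/2}$.

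Let $\mathcal J_t$ be the map on covariances induced by $y\mapsto y-tX_j$. It lowers $\beta_j$ by exactly $t$. For $|t|\le C\delta'$ it sends $\Theta_{\delta'}$ into $\Theta_{C\delta'}$, and it is affine in $h$ with linear part of norm at most $1+C\delta'$.

For a test $T\in[0,1]$, let $f(h)$ be its rejection probability at $\mathcal J_{m_0}h$. Lemma~\ref{le:info} and \eqref{eq:flow} give
\[
\Big|\frac d{ds}\E[\chi f(h_s)]\Big|\le\Lambda\sqrt V,\qquad\Lambda=C(1+C\delta')^L .
\]
At $s=0$ the coefficient is $t=\psi(h_0)-m_0$. Applying $\mathcal J_t$ produces a null parameter, and changes the law of the data by at most $C\sqrt n|t|$ in total variation, by Pinsker's inequality. So the average rejection probability at $s=0$ is at most $\alpha+C\delta'$. The same bound, with a larger $C$, holds at $s_1=\delta'/(\Lambda\sqrt V)$.

By \eqref{eq:speed} and \eqref{eq:F}, for small $\delta'$,
\[
|m_{s_1}-m_0|\ge c\delta'(1-C\delta')^{CL}\sqrt V\ge2n^{-1/2+c'}
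\]
for some $c'>0$. Thus the prior at $s_1$ puts mass $1-o(1)$ on $|\beta_j|\ge n^{-1/2+c'}$. Choosing $C\delta'<\min(\delta,\alpha'-\alpha)$ proves (c). \qed

\subsection{Proofs of the corollaries}\label{app:cor}

\emph{Corollary~\ref{cor:fdr}.} This is the usual argument under weak dependence \cite{sts}. The quadratic form $u\mapsto v_u$ has eigenvalues of order $1/n$. So the associated correlation matrix has bounded operator norm, and all but $o(p^2)$ of its entries tend to zero. By Theorem~\ref{th:up} and the Cram\'er--Wold device, all but $o(p^2)$ pairs of null $p$-values are asymptotically independent and uniform.

Let $p_0$ be the number of nulls. By Chebyshev's inequality and monotonicity, the number of null $p$-values below $t$ is $p_0t+o_P(p)$, uniformly in $t$. If $N\ge\kappa p$ variables are selected, the cutoff is $qN/p$. The false discovery proportion is then at most $q+o_P(1)$. For the last claim, the $p$-values of the large coefficients tend to zero in probability, so the cutoff is at least $q\kappa$ with probability tending to one. \qed

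\emph{Corollary~\ref{cor:phase}.} Changing $\Sigma$ or $\Sigma_0$ by $O(\delta)$ in operator norm changes $\Omega$, $a$, $P_i$ and $n\cC$ by $O(\delta)$. By monotonicity, $r$ changes by a factor $1+O(\delta)$. Each $v_k$ changes by at most $C^k\delta/n$, and the tails of $\sum v_k$ are uniformly geometric. Apply Theorem~\ref{th:up}, with $2K$ and $\epsilon/2$, at every point of $\Theta_\delta$. This gives the upper bound, and Theorem~\ref{th:low}(a) gives the lower bound. \qed

\subsection{Proof of Proposition \ref{pr:pat}}

The entries of $\cT$ are a rearrangement of the entries of the covariance of $G^\circ$. So changing that covariance by $x$ in Hilbert--Schmidt norm changes $r$ by at most $x$.

(a) Replace $\Sigma_0$ by $\Gamma_0\oplus1$. Each $P_i$ and each $P_i\Sigma P_i$ changes by a matrix of bounded rank and bounded norm. So $\cI/n$, $\cX/n$ and $n\cC$ change by $O(\sqrt d)$ in Hilbert--Schmidt norm, and $r$ changes by $O(n^{-1/2})$. For the new working covariance, $\widehat\Gamma$ is \eqref{eq:lin} computed from the covariates alone.

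(b) Let $N$ be the error of the pairwise-complete estimate of $\Gamma$ when $\Gamma=I$. Its entries on and above the diagonal are uncorrelated, with variances $(1+\mathbf 1_{j=k})/n_{jk}$. The map $H\mapsto\E NHN$ acts on diagonal matrices as $\Phi+O(1/n)$, and on off-diagonal matrices with norm $O(1/n)$. So its norm is $\lambda_{\max}(\Phi)+O(1/n)$.

For general $\Gamma$, the covariance of the pairwise estimate is at most $\lambda_{\max}(\Gamma)^2$ times that of $N$. The inverse Fisher information of the covariates is at least $\lambda_{\min}(\Gamma)^2$ times that of $N$. Whitening multiplies the maximum of $\E\tr(HNHN)$ by a factor between $\lambda_{\max}(\Gamma)^{-2}$ and $\lambda_{\min}(\Gamma)^{-2}$. Monotonicity and part (a) complete the proof.

(c) Here $v_1=\phi_j$, $A_{ab}=0$, $A_{bb}=\diag(\phi)$ and $A_{aa}=\diag((1+\mathbf 1_{j=k})/n_{jk})_k$. Substitute in \eqref{eq:v} and use the description of $\cT$ from (b).

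(d) By (a) we may discard $y$. Let $P$ be the padded inverse of $(\Gamma_0)_{OO}$. By the matrix Bernstein inequality, $\cI/n$ and $\cX/n$ are within $o_P(1)$, in operator norm, of $\E[P\otimes P]$ and $\E[P\Gamma P\otimes P\Gamma P]$. By monotonicity, we may use these expectations when computing $r$.

Deleting $j$ from $O$ subtracts $q_jq_j^\top$ from $P$, where $q_j=Pe_j/\sqrt{P_{jj}}$, and $\sum_{j\in O}q_jq_j^\top\preceq CI$. Let $Z$ be either $P$ or $P\Gamma P$. For symmetric $A$, the deletion changes $\ip AZ$ by at most $C\|Aq_j\|$. The Efron--Stein inequality gives $\mathrm{Var}\ip AZ\le C\|A\|^2$. With an independent copy $Z'$, it follows that
\[
\|\E[Z\otimes Z]-\E Z\otimes\E Z\|^2=\E\ip{Z-\E Z}{Z'-\E Z}^2\le Cp .
\]
So, up to $O(n^{-1/2})$ in Hilbert--Schmidt norm, the covariance of $G^\circ$ is $A\mapsto(2/n)\Xi A\Xi$, where
\[
\Xi=\Gamma^{-1/2}(\E P)^{-1}\,\E[P\Gamma P]\,(\E P)^{-1}\Gamma^{-1/2}.
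\]
For this covariance, $\cT(H)=\{\tr(\Xi H)\Xi+\Xi H^\top\Xi\}/n$, whose norm is $\tr\Xi^2/n+O(1/n)$.

If $\Gamma_0=\Gamma$, then $P\Gamma P=P$ and $\Xi=M^{-1}$. If $\Gamma_0=I$, then
\[
(\E P)^{-1}\E[P\Gamma P](\E P)^{-1}=\Gamma+\diag\big((\rho_j^{-1}-1)\Gamma_{jj}\big).
\]
These two cases give the stated formulas. \qed

\begin{thebibliography}{99}\small
\bibitem{bbvh} Bandeira, A., Boedihardjo, M. and van Handel, R. (2023). Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234.
\bibitem{bh} Benjamini, Y. and Hochberg, Y. (1995). Controlling the false discovery rate. \emph{J. R. Stat. Soc. B} 57.
\bibitem{bhat} Bhattacharyya, A. (1946). On some analogues of the amount of information and their use in statistical estimation. \emph{Sankhy\=a} 8.
\bibitem{ck} Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
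\bibitem{clm} Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
\bibitem{ehk} Evans, D. and H{\o}egh-Krohn, R. (1978). Spectral properties of positive maps on $C^*$-algebras. \emph{J. London Math. Soc.} 17.
\bibitem{gl} Gill, R. and Levit, B. (1995). Applications of the van Trees inequality. \emph{Bernoulli} 1.
\bibitem{abslope} Jiang, W., Bogdan, M., Josse, J., Miasojedow, B., Ro\v{c}kov\'a, V. and the TraumaBase Group (2019). Adaptive Bayesian SLOPE -- high-dimensional model selection with missing values. arXiv:1909.06631.
\bibitem{jr} Jurczak, K. and Rohde, A. (2017). Spectral analysis of high-dimensional sample covariance matrices with missing observations. \emph{Bernoulli} 23.
\bibitem{kv} Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. \emph{NeurIPS}.
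\bibitem{lw} Loh, P.-L. and Wainwright, M. (2012). High-dimensional regression with noisy and missing data. \emph{Ann. Statist.} 40.
\bibitem{np} Nualart, D. and Peccati, G. (2005). Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.} 33.
\bibitem{pt} Peccati, G. and Tudor, C. (2005). Gaussian limits for vector-valued multiple stochastic integrals. \emph{S\'eminaire de Probabilit\'es} XXXVIII.
\bibitem{rans} Ransford, T. (1995). \emph{Potential Theory in the Complex Plane}. Cambridge University Press.
\bibitem{rb} Risebrow, B. M. and Berrett, T. B. (2026). Semi-supervised linear regression with missing covariates. arXiv:2602.13729.
\bibitem{robins} Robins, J., Li, L., Tchetgen Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2.
\bibitem{rrz} Robins, J., Rotnitzky, A. and Zhao, L. P. (1994). Estimation of regression coefficients when some regressors are not always observed. \emph{J. Amer. Statist. Assoc.} 89.
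\bibitem{sts} Storey, J., Taylor, J. and Siegmund, D. (2004). Strong control, conservative point estimation and simultaneous conservative consistency of false discovery rates. \emph{J. R. Stat. Soc. B} 66.
\bibitem{tropp} Tropp, J. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12.
\bibitem{vm} Verchand, K. A. and Montanari, A. (2024). High-dimensional logistic regression with missing data: imputation, regularization, and universality. arXiv:2410.01093.
\bibitem{wwbs} Wang, Y., Wang, J., Balakrishnan, S. and Singh, A. (2019). Rate optimal estimation and confidence intervals for high-dimensional regression with missing covariates. \emph{J. Multivariate Anal.} 174.
\bibitem{xml} Xue, F., Ma, R. and Li, H. (2021). Statistical inference for high-dimensional linear regression with blockwise missing data. arXiv:2106.03344.
\end{thebibliography}
\end{document}
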